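\documentclass[oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\hn}{\mathbf{H}^n_\C}
\newcommand{\g}{\mathbf{g}}
\newcommand{\dlog}{d\log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rk}[theo]{Remark}

\title{Complex hyperbolic lattices with variable cone angles and hypergeometric local systems on the sphere}
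\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The lattices of Deligne and Mostow \cite{DM} belong to continuous families, obtained by changing the cone angles in Thurston's description \cite{thurston}.
We prove that this property characterises hypergeometric lattices.
If the cone angles of a finite volume ball quotient of dimension $n\geq 2$ can be varied, then up to commensurability the quotient is birational to a finite cover of the moduli space of $n+3$ points on the sphere.
The lattice is the monodromy group of the cohomology of a local system on the sphere whose monodromy around $n+1$ of the points is a pseudo-reflection.
The converse also holds.
The Deligne--Mostow construction is the case in which this local system has rank one.
\end{abstract}

\section{Introduction}

A basic problem about lattices in $PU(n,1)$, $n\ge 2$, is to understand where the non-arithmetic ones come from.
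Twenty-three commensurability classes of them are known for $n=2$ (see \cite{DPP} and \cite{yu}), two for $n=3$ (see \cite{deraux}) and none for $n\geq 4$.

Deligne and Mostow \cite{DM, mostow} obtained lattices from the cohomology of a rank one local system on a sphere with $n+3$ punctures.
Thurston \cite{thurston} described the same groups using flat cone metrics, and Pasquinelli \cite{pasquinelli} turned this description into fundamental domains for the two-dimensional examples with three fold symmetry.
Barthel, Hirzebruch and H\"ofer \cite{BHH}, and later Couwenberg, Heckman and Looijenga \cite{CHL}, replaced the configuration space of points by complements of other arrangements.
Both known non-arithmetic classes in dimension three, and the recent example of Yu \cite{yu}, arise in this setting.

These constructions share one feature.
They start from a variety carrying a family of complex hyperbolic structures whose cone angles move continuously, and they find lattices at special values of the angles.
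It is natural to ask which varieties can carry such a family.
A priori they need have nothing to do with points on the sphere.

In this paper we answer this question for lattices, in every dimension.
We say that a lattice has variable cone angles if its holonomy representation can be deformed on some Zariski open subset of the quotient.
We prove that, up to commensurability, \emph{the lattices with variable cone angles are exactly those given by the Deligne--Mostow construction with a local system of arbitrary rank}.
More precisely, to such a lattice we attach a local system on $\C^*$ minus $n+1$ points.
Its monodromy around each of these points is a pseudo-reflection, and its orbit under the braid group is finite.
The orbit defines a finite cover of the moduli space of the points, and this cover is birational to the ball quotient.
The lattice is the monodromy group of the cohomology of the local system, and twisting the local system by $z^\nu$ moves the cone angles.
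This is Theorem \ref{main}.
We deduce it from Theorem \ref{local}, which makes no discreteness assumption and applies to local systems of rank $n+1$ on varieties of dimension $n$.

We do not construct new lattices, and we do not decide whether non-arithmetic lattices exist for $n\geq4$.
The theorem says nothing about lattices whose angles cannot move.
What it shows is that any lattice found by varying angles, on any variety, comes from a finite braid group orbit.

Sections \ref{ball} and \ref{hyper} introduce the two classes of lattices that we compare.
In Section \ref{moving} we show that a deformation can be arranged into a family of connections depending rationally on a parameter $\nu$, and that the connections at $\nu$ and $\nu+1$ are isomorphic.
This isomorphism generalises Gauss's contiguity relations.
In Section \ref{large} we let $\nu$ tend to infinity.
The isomorphism then has $n+1$ leading eigenvalues, which will be the positions of the points on the sphere.
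In Section \ref{sphere} an inverse Mellin transform produces the local system.
The main theorem is proved in Section \ref{mainthm}, and Section \ref{known} relates it to the known examples.

Several ideas come from earlier work.
The use of Ax's theorem in Section \ref{moving} goes back to Simpson \cite{simpson} and is applied to rigid local systems by Budur, Lerer and Wang \cite{BLW}.
The normal subgroup argument in Section \ref{large} is modelled on Zuo's factorisation theorem \cite{zuo}.
The algebraic Mellin transform is due to Loeser and Sabbah \cite{LS}, and Lemma \ref{simple} is an explicit case of the stationary phase principle in \cite{garcia}.
On curves, Katz \cite{katz} showed that rigid local systems are built by convolution.
The closest results in higher dimension relate complex reflection groups to isomonodromic deformations \cite{boalch, KMS, AL}.
They start from a reflection group or a flat structure, whereas we start only from the existence of a deformation.

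\section{Complex hyperbolic space and cone angles}\label{ball}

\subsection{Definition}

Throughout, $n\geq 2$.
The complex hyperbolic space $\hn$ is the ball of negative lines in $\C^{n+1}$, for a Hermitian form of signature $(n,1)$.
If $\Gamma<PU(n,1)$ is a lattice, then $X=\Gamma\backslash\hn$ is a quasi-projective variety (see \cite{mok} for the non-arithmetic case with cusps).
We call a representation \emph{rigid} if all representations close enough to it are conjugate to it.

We will need two classical theorems.

\begin{theo}[\cite{weil}, \cite{GR}]\label{weil}
A lattice in $SU(n,1)$, $n\geq2$, is rigid in $SL_{n+1}(\C)$.
\end{theo}

\begin{theo}[{\cite[1.12--1.13]{deligne87}}]\label{hodge}
A polarised complex variation of Hodge structure on a smooth quasi-projective variety is a direct sum of subvariations with irreducible monodromy.
An irreducible local system underlies at most one such variation, up to renumbering.
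\end{theo}

The variations that concern us are given by equivariant holomorphic maps from the universal cover of a variety to $\hn$.
Their Hodge filtration consists of a single line subbundle, the negative line.

\subsection{Cone angles}

Let $U\subset X$ be a non-empty Zariski open set over which $\hn\to X$ is unramified.
This covering defines the \emph{holonomy}, a surjection $\rho_0\colon\pi_1(U)\to\Gamma$.

\begin{defin}\label{variable}
The lattice $\Gamma$ has \emph{variable cone angles} if, for some $U$, the holonomy is not rigid as a representation into $PGL_{n+1}(\C)$.
\end{defin}

A family of complex hyperbolic cone metrics on $X$ which contains the original metric and has non-constant angles gives such a deformation.
The next lemma, together with Theorem \ref{weil}, shows that every deformation must change the rotation angle around some totally geodesic hypersurface.

\begin{lemma}\label{meridian}
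Let $\Gamma<SU(n,1)$ be a torsion-free lattice.
Let $D$ be a component of $X\setminus U$ of codimension one, with meridian $m\in\pi_1(U)$.
If $\rho\colon\pi_1(U)\to SL_{n+1}(\C)$ is close to $\rho_0$ and $\rho(m)\neq I$, then $D$ is totally geodesic, and $\rho(m)$ is diagonalisable with two distinct eigenvalues, of multiplicities $n$ and $1$.
\end{lemma}

\begin{proof}
Let $D^\circ\subset D$ be the set of smooth points of $X\setminus U$.
Let $G<\pi_1(U)$ be the image of the fundamental group of a punctured tubular neighbourhood of $D^\circ$.
Then $m$ is central in $G$, and $\rho_0(G)$ is the monodromy group of the tautological variation restricted to $D^\circ$.

By Theorem \ref{hodge} this variation splits into irreducible subvariations, and the Hodge line lies in one of them.
That summand contains every line in a lift of $D^\circ$ to $\hn$.
The lift is a hypersurface, so the summand has rank at least $n$, and if the rank is $n$ then $D$ is totally geodesic.
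Hence the commutant of $\rho_0(G)$ is $\C$ or $\C\times\C$, and the second case occurs only for $D$ totally geodesic.

Suppose that $\rho_i\to\rho_0$ and $\rho_i(m)\neq I$.
For large $i$ the matrix $\rho_i(m)$ is not scalar, since it is close to $I$ and has determinant one.
Rescale its trace-free part to have norm one.
A subsequence converges to a non-zero trace-free element of the commutant of $\rho_0(G)$.
So this commutant is $\C\times\C$, and the limit has two distinct eigenvalues, of multiplicities $n$ and $1$.
By semicontinuity the commutant of $\rho_i(G)$ has dimension at most two, so $\rho_i(m)$ satisfies a quadratic equation.
The lemma follows.
\end{proof}

We now isolate the properties of the holonomy that we will use.

\begin{defin}\label{admissible}
Let $U$ be a smooth connected quasi-projective variety of dimension $n$.
Fix a smooth projective compactification $\overline U$ whose boundary $\Sigma=\bigcup\Sigma_j$ has simple normal crossings.
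A representation $\rho_0\colon\pi_1(U)\to SL_{n+1}(\C)$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(R.1)] Its image is Zariski dense.
\item[(R.2)] The group $\rho_0(\pi_1(F))$ is infinite whenever $F$ is a smooth connected variety of positive dimension and $F\to U$ is a quasi-finite morphism whose image contains a very general point.
\item[(R.3)] A representation close to $\rho_0$, with the same eigenvalues as $\rho_0$ on the meridian of each $\Sigma_j$, is conjugate to $\rho_0$.
\item[(R.4)] It is not rigid.
\end{itemize}
\end{defin}

\begin{prop}\label{reduction}
A lattice with variable cone angles has a subgroup of finite index which lifts isomorphically to a torsion-free lattice $\Gamma<SU(n,1)$ whose holonomy, on a suitable $U$, is admissible.
\end{prop}

\begin{proof}
Selberg's lemma gives a torsion-free normal subgroup $\Gamma$ of finite index in the preimage of the lattice in $SU(n,1)$.
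Let $U$ be the preimage of the open set in Definition \ref{variable}.
Since $\Gamma$ is normal and has trivial centraliser in $PGL_{n+1}(\C)$, a deformation which becomes trivial on $\pi_1(U)$ was already trivial.
Small deformations lift to $SL_{n+1}(\C)$, so (R.4) holds.

Borel's density theorem gives (R.1).
If (R.2) failed, then $\rho_0(\pi_1(F))$ would be trivial and $F$ would have a non-constant holomorphic map to $\hn$.
But bounded holomorphic functions on a quasi-projective variety are constant.

For (R.3), the components of $X\setminus U$ of codimension one occur among the $\Sigma_j$.
A representation as in (R.3) is unipotent on their meridians, and hence trivial on them by Lemma \ref{meridian}.
It therefore factors through $\pi_1(X)=\Gamma$, and Theorem \ref{weil} applies.
\end{proof}

\section{Hypergeometric local systems}\label{hyper}

In this section we describe the Deligne--Mostow construction for local systems of any rank.

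\subsection{Tuples and Hurwitz spaces}

Let $u=\{u_1,\dots,u_{n+1}\}\subset\C^*$.
The group $\pi_1(\C^*\setminus u)$ is free on loops $x_0,x_1,\dots,x_{n+1}$ around $0,u_1,\dots,u_{n+1}$.
We choose them so that $x_0x_1$ is represented by a simple loop enclosing only $0$ and $u_1$.

\begin{defin}
A \emph{tuple} of rank $r$ is a collection $\g=(g_0,s_1,\dots,s_{n+1})$ of elements of $GL_r(\C)$ which acts irreducibly on $\C^r$ and satisfies $\rank(s_a-I)=1$ for all $a$.
\end{defin}

A tuple is the monodromy of a local system $\V$ on $\C^*\setminus u$.
No condition is imposed at $0$ or at $\infty$.

Up to rescaling, the sets $u$ are parametrised by the orbifold $\mathcal Q=M_{0,n+3}/S_{n+1}$.
Moving $u$ carries $\V$ along, so the orbifold fundamental group of $\mathcal Q$ acts on conjugacy classes of tuples.
If the orbit of $\g$ is finite, its stabiliser defines a connected finite cover $H(\g)\to\mathcal Q$, which we call the \emph{Hurwitz space} of $\g$.

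\subsection{The monodromy group}

Let $j$ be the inclusion of $\C^*\setminus u$ in $\C^*$, and put
\[
W(\g)=H^1(\C^*,j_*\V).
\]
This is the space of cocycles $c\colon\pi_1(\C^*\setminus u)\to\C^r$ with $c(x_a)\in\im(s_a-I)$ for $a\geq1$, modulo coboundaries.
There are $r+n+1$ parameters for the cocycles and $r$ for the coboundaries, so $\dim W(\g)=n+1$.
Geometrically, a cocycle turns each $s_a$ into an affine map fixing a hyperplane, and the class of $c$ records the positions of these $n+1$ hyperplanes.
For $r=1$ they are points, the vertices of one of Thurston's polygons.

The only automorphisms of $\V$ are scalars.
So for a finite orbit the spaces $W(\g)$ form a projective local system on $H(\g)$.
We write
\[
\rho_\g\colon\pi_1(H(\g))\to PGL_{n+1}(\C)
\]
for its monodromy, and $\Gamma(\g)$ for the image.

\begin{defin}
A tuple $\g$ with finite orbit \emph{uniformises} if $\Gamma(\g)$ is conjugate to a lattice in $PU(n,1)$, and there is an isomorphism between non-empty Zariski open subsets of $H(\g)$ and of $\Gamma(\g)\backslash\hn$ which identifies $\rho_\g$ with the holonomy.
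\end{defin}

\subsection{Twisting}

For $t\in\C^*$ let $\g_t=(tg_0,s_1,\dots,s_{n+1})$.
This amounts to multiplying the sections of $\V$ by a power of $z$, so it commutes with moving $u$.
Hence $H(\g_t)=H(\g)$, and $\rho_{\g_t}$ depends holomorphically on $t$.

\begin{lemma}\label{twist}
If $\g$ has finite orbit, then $\rho_\g$ is not rigid.
\end{lemma}

\begin{proof}
Let $T$ be the Dehn twist about $w=x_0x_1$.
It conjugates $x_0$ and $x_1$ by $w$ and fixes the other generators.
Some power $T^m$, $m\geq 1$, fixes the class of $\g$.
Putting $G=(g_0s_1)^m$, this means that there is a matrix $Q$ such that $QG$ commutes with $g_0$ and $s_1$, while $Q$ commutes with $s_2,\dots,s_{n+1}$.
The same $Q$ works for every $\g_t$, and $T^m$ acts on $W(\g_t)$ by $c\mapsto Q\,(c\circ T^m)$.

For all but finitely many $t$, the matrix $tg_0s_1-I$ is invertible.
Each class then has a unique representative with $c(w)=0$, and the vectors $c(x_1),\dots,c(x_{n+1})$ are coordinates on $W(\g_t)$.
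In these coordinates $T^m$ acts by
\[
c(x_1)\mapsto t^m\,QG\,c(x_1),\qquad c(x_a)\mapsto Q\,c(x_a)\quad(a\geq2).
\]
Its eigenvalues are therefore $t^m\lambda_1,\lambda_2,\dots,\lambda_{n+1}$, with the $\lambda_a$ independent of $t$.
So its projective conjugacy class is not constant near $t=1$.
\end{proof}

\section{Moving the angles}\label{moving}

From here until the end of Section \ref{sphere}, $\rho_0$ is an admissible representation.
In this section we place it in a one-parameter family with a contiguity relation.

Consider flat connections $(E,\nabla)$ on vector bundles over $\overline U$, with logarithmic poles along $\Sigma$.
The eigenvalues of the residues are the \emph{exponents}.
An exponent $\alpha$ along $\Sigma_j$ gives an eigenvalue $e^{-2\pi i\alpha}$ of the meridian.
We call the connection \emph{good} if no two exponents along the same $\Sigma_j$ differ by a non-zero integer.
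We will use three known facts.

\begin{itemize}
\item[(a)] (Deligne \cite{deligne70}.) Every representation is the monodromy of a good connection, and a good connection is determined by its monodromy and its exponents.
An isomorphism between the monodromies of two logarithmic connections is induced by a horizontal algebraic map with poles along $\Sigma$.
\item[(b)] (Nitsure \cite{nitsure93, nitsure99}; see also \cite{BLW}.) Stable logarithmic connections with a given Hilbert polynomial have a quasi-projective moduli space.
Connections with irreducible monodromy are stable.
The monodromy map to the character variety is holomorphic, and it is a local isomorphism at good connections with irreducible monodromy.
\item[(c)] (Ax \cite{ax}.) Let $Y\subset\C^N$ be an irreducible algebraic variety.
If the image of $Y$ under $\alpha\mapsto(e^{-2\pi i\alpha_1},\dots,e^{-2\pi i\alpha_N})$ lies in an algebraic set of dimension $\dim Y$, then $Y$ is a translate of a linear subspace defined over $\Q$.
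\end{itemize}

\begin{prop}\label{family}
There are a cofinite set $B\subset\C$ containing $0$ and an algebraic family $(E_\nu,\nabla_\nu)$, $\nu\in B$, of logarithmic connections with the following properties.
\begin{enumerate}
\item The monodromy $\rho_\nu$ takes values in $SL_{n+1}(\C)$ and is the given representation at $\nu=0$.
\item The vector of exponents is $\alpha_0+\nu\delta$, where $\delta$ is a non-zero integer vector.
\item Over $U$ there is a horizontal isomorphism $S(\nu)\colon E_{\nu+1}\to E_\nu$, depending rationally on $\nu$.
\item For each $\gamma\in\pi_1(U)$, the function $\tr\rho_\nu(\gamma)$ extends to an entire function of period one.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a good connection $e_0$ with monodromy $\rho_0$.
Let $\mathcal M$ be the moduli space of stable logarithmic connections on vector bundles, with the same Hilbert polynomial and determinant as $e_0$, together with an ordering $\alpha\in\C^N$ of their exponents.
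Let $\mathcal R$ be the $SL_{n+1}(\C)$-character variety, together with an ordering $\mu\in(\C^*)^N$ of the eigenvalues of the meridians.
By (b), the monodromy map $\mathcal M\to\mathcal R$ is an isomorphism near $e_0$, and it satisfies $\mu=e^{-2\pi i\alpha}$.
By (R.3), the base points are isolated in their fibres under $\mu$ and $\alpha$.

By (R.4) there is an irreducible component $Z\subset\mathcal M$ through $e_0$ of dimension $\ell\geq1$.
The Zariski closure $Y$ of $\alpha(Z)$ also has dimension $\ell$.
A local branch of $Z$ at $e_0$ is mapped into a component of $\mathcal R$ of dimension $\ell$.
So (c) applies, and $Y$ contains a line $\alpha_0+\C\delta$ with $\alpha_0=\alpha(e_0)$ and $\delta$ a non-zero integer vector.

This line is cut out of $Y$ by $\ell-1$ equations, so its preimage in $Z$ contains an irreducible curve through $e_0$.
Let $B$ be the normalisation of this curve.
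On $B$ we have $\alpha=\alpha_0+\nu\delta$ for a non-constant regular function $\nu$.
The Brauer group of a complex curve is trivial, so $B$ carries a universal family.
In the same way, the preimage in $\mathcal R$ of the curve $e^{-2\pi i(\alpha_0+\C\delta)}$ is one-dimensional near the base point.
By analytic continuation, the monodromy map sends all of $B$ into an irreducible algebraic curve in $\mathcal R$ on which $\mu$ is not constant.

Take $c\in\C$ outside a suitable countable set.
Then every element of $c+\Z$ is a value of $\nu$, and the connections over these values are good and have irreducible monodromy.
They all have the same $\mu$, so only finitely many monodromies occur.
Hence there are $b,b'\in B$ with isomorphic monodromy and with $\nu(b')=\nu(b)+m$ for some integer $m\geq1$.
Fix a value of $m$ that occurs for uncountably many $c$.

By (a), the connections at $b'$ and $b$ are related by a horizontal map with poles along $\Sigma$.
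Its order along $\Sigma_j$ is, up to sign, the difference of an exponent at $b$ and an exponent at $b'$.
For $c$ outside a countable set, such a difference can be an integer only when the two entries of $\delta$ involved are equal.
So the order of the poles is bounded independently of $c$.
The existence of a non-zero horizontal map with poles of bounded order is a Zariski closed condition on $(b,b')$.
We obtain an algebraic curve of such pairs in $B\times B$.

By the uniqueness in (a), a general $b$ determines $b'$ and conversely.
So this curve is the graph of an automorphism $\tau$ of the smooth completion of $B$, with $\nu\circ\tau=\nu+m$.
The critical values of $\nu$ in $\C$ form a finite set invariant under translation by $m$, so there are none.
Thus $\nu$ has degree one and identifies $B$ with a cofinite subset of $\C$.

Replace $\delta$ by $m\delta$ and rescale $\nu$, so that $m=1$.
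The horizontal maps at the generic point of the graph give $S(\nu)$.
Finally, $\tr\rho_\nu(\gamma)$ is holomorphic outside a finite set and has period one, so it is entire.
\end{proof}

\section{Large values of the parameter}\label{large}

We now extract $n+1$ algebraic functions on $U$ from the behaviour of $S(\nu)$ at infinity.

Let $K=\C(U)$, and let $k$ be its algebraic closure.
Choose a basis of the generic fibre of the family over $K(\nu)$.
Then $\nabla_\nu=d+A(\nu)$, where $d$ acts on $K$ and $A$ is a matrix of one-forms, rational in $\nu$.
The matrix $S(\nu)$ lies in $GL_{n+1}(K(\nu))$, and being horizontal means that
\begin{equation}\label{compat}
dS(\nu)=S(\nu)A(\nu+1)-A(\nu)S(\nu).
\end{equation}
A change of basis $P$ replaces $S$ by $P(\nu)^{-1}S(\nu)P(\nu+1)$ and $A$ by $P^{-1}AP+P^{-1}dP$.
We use the symbols $O$ and $o$ for the order of Puiseux series in $1/\nu$.

\subsection{The normal form}

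The following is a weak form of the formal classification of difference equations (see \cite{praagman} and \cite[Chapter 6]{PS}).

\begin{theo}\label{normal}
There are an integer $q\geq1$ and a change of basis over $k((\nu^{-1/q}))$ after which $S$ is block diagonal, with blocks
\[
S_a=h_a(\nu)\bigl(I+C_a\nu^{-1}+o(\nu^{-1})\bigr),\qquad h_a=\nu^{\sigma_a}u_a\,(1+o(1)).
\]
Here $h_a$ is a scalar series, $\sigma_a\in\Q$, $u_a\in k^*$, and $C_a$ is a matrix over $k$.
For $a\neq b$ the ratio $h_a/h_b$ is not of the form $1+O(\nu^{-1})$, and no two eigenvalues of $C_a$ differ by a non-zero rational number.
\end{theo}

Let $r_a$ be the size of the block $S_a$.
Let $\Theta$ be the block diagonal matrix with scalar blocks $\dlog u_a$.

\begin{lemma}\label{connection}
In this basis $A$ is block diagonal and $A=\nu\Theta+O(\nu^{1-1/q})$.
Moreover, $\prod u_a^{r_a}$ is constant.
\end{lemma}

\begin{proof}
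Write $A=\nu\Theta+R$.
Since $\Theta$ commutes with $S$, equation \eqref{compat} becomes
\[
S(\nu)R(\nu+1)-R(\nu)S(\nu)=dS-\Theta S.
\]
The right hand side is block diagonal, and its $a$-th block is $o(h_a)$.

For $a\neq b$ we get $S_aR_{ab}(\nu+1)=R_{ab}(\nu)S_b$.
Shifting $\nu$ changes a series only by terms of relative order $\nu^{-1}$.
So $R_{ab}\neq0$ would give $h_a/h_b=1+O(\nu^{-1})$, which is excluded.

Now suppose that $R_{aa}$ has leading term $R_0\nu^m$ with $m\geq1$.
Dividing the diagonal equation by $h_a$ and taking the coefficient of $\nu^{m-1}$ gives $mR_0+[C_a,R_0]=0$.
Then two eigenvalues of $C_a$ differ by $m$, which is also excluded.

Finally, the determinant of $\nabla_\nu$ is trivial on $U$.
So in any basis $\tr A$ is the logarithmic derivative of a series in $1/\nu$, and hence is $O(1)$.
This forces $\tr\Theta=0$.
\end{proof}

We now turn the formal statement into an estimate.
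Truncate the change of basis at a sufficiently high order.
Its entries become Laurent polynomials in $\nu^{1/q}$ over a finite extension $K'$ of $K$, and the expansions of $S$ and $A$ are unchanged up to any prescribed order.

Let $U'$ be a variety with function field $K'$, finite and \'etale over a Zariski open subset of $U$.
Only finitely many elements of $K'$ occur as coefficients of the numerators and denominators involved.
After shrinking $U'$, we may assume that they are all regular, and that the $u_a$ and the leading coefficients of the denominators do not vanish.
Then, over a compact subset of $U'$ and for $|\nu|$ large, our basis is a frame of $E_\nu$ and the expansions hold uniformly.
Integrating the connection along a loop $\gamma$ in $U'$, we obtain in this frame
\begin{align}
\|\rho_\nu(\gamma)\|&\leq \exp(C_\gamma|\nu|), \label{growth}\\
\|\rho_\nu(\gamma)\|&\leq \exp(C_\gamma|\nu|^{1-1/q})\quad\text{if all the $u_a$ are constant along $\gamma$.}\label{slow}
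\end{align}

\subsection{The points on the sphere}

This is where we use that the rank is exactly one more than the dimension.

\begin{prop}\label{points}
There are $n+1$ blocks, each of size one, and the ratios $u_2/u_1,\dots,u_{n+1}/u_1$ are algebraically independent over $\C$.
\end{prop}

\begin{proof}
There are at most $n+1$ blocks, and $\prod u_a^{r_a}$ is constant.
So it is enough to prove that the map $u=(u_a)$ is generically finite on $U'$.

Suppose that it is not.
After shrinking $U'$, the map $u$ factors through a locally trivial topological fibration with smooth connected algebraic fibres of positive dimension.
Let $F$ be a very general fibre.
The image $\Pi$ of $\pi_1(F)$ in $\pi_1(U')$ is a normal subgroup.
The image of $\pi_1(U')$ has finite index in $\pi_1(U)$, so $\rho_0(\pi_1(U'))$ is Zariski dense by (R.1).
By (R.2) its normal subgroup $\rho_0(\Pi)$ is infinite, and hence it is Zariski dense too.

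Let $\gamma\in\Pi$.
By \eqref{slow}, the entire function $\tr\rho_\nu(\gamma)$ has order less than one.
It is periodic, so it is constant: by Jensen's formula, a non-zero entire function of order less than one cannot vanish on $\Z$.
Thus $\rho_\nu|_\Pi$ has the same character as the irreducible representation $\rho_0|_\Pi$.
After conjugating $\rho_\nu$, the two are equal.

For $\gamma\in\pi_1(U')$ the matrix $\rho_0(\gamma)^{-1}\rho_\nu(\gamma)$ then centralises $\rho_0(\Pi)$.
So it is a scalar, and in fact an $(n+1)$-th root of unity.
Hence the eigenvalues of $\rho_\nu(\gamma)$ take only finitely many values as $\nu$ varies.
Every meridian has a non-trivial power in the image of $\pi_1(U')$, so this contradicts $\delta\neq0$.
\end{proof}

\begin{lemma}\label{slopes}
The numbers $\sigma_a$ are all equal.
\end{lemma}

\begin{proof}
Fix a point of $U'$ and a large real number $c$ such that $\rho_c$ is irreducible on $\pi_1(U')$.
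At this point put
\[
T_m=S(c)S(c+1)\cdots S(c+m-1),
\]
so that $\rho_{c+m}=T_m^{-1}\rho_c\,T_m$.
Finitely many of the matrices $\rho_c(\gamma)$ span the full matrix algebra.
By \eqref{growth}, conjugation by $T_m$ therefore has norm at most $C^m$ for some constant $C$.
Enlarging $C$ if necessary, we get
\begin{equation}\label{condition}
\|T_m\|\,\|T_m^{-1}\|\leq C^m.
\end{equation}

Let $\sigma$ be the largest of the $\sigma_a$, and let $\bar\sigma$ be their mean.
We have $S(\nu)=\nu^\sigma(\Delta+o(1))$, where $\Delta$ is diagonal and its non-zero entries are those with $\sigma_a=\sigma$.
Split a row vector as $(y',y'')$, with $y'$ consisting of the coordinates for which $\sigma_a=\sigma$.
Since $c$ is large, each factor $\Delta+o(1)$ preserves the cone $\|y''\|\leq\|y'\|$.
On this cone it multiplies $\|y'\|$ by at least a fixed positive constant.
Hence $\|T_m\|\geq\varepsilon^m(m!)^\sigma$ for some $\varepsilon>0$.

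On the other hand, decreasing $\varepsilon$ if necessary,
\[
\|T_m^{-1}\|\geq|\det T_m|^{-1/(n+1)}\geq\varepsilon^m(m!)^{-\bar\sigma}.
\]
Comparing with \eqref{condition} gives $\sigma=\bar\sigma$.
\end{proof}

Let $z$ denote the operator on column vectors given by
\[
(zm)(\nu)=S(\nu)\,m(\nu+1).
\]

\begin{cor}\label{shape}
After multiplying $S$ by an integer power of $\nu$, the following hold.
\begin{enumerate}
\item In some basis of $k(\nu)^{n+1}$ we have $S=\diag(u_1,\dots,u_{n+1})+O(\nu^{-1})$.
\item The polynomial $p(z)=\prod(z-u_a)$ has coefficients in $K$.
\item No proper non-zero $k(\nu)$-subspace of $k(\nu)^{n+1}$ is stable under $z$.
\end{enumerate}
\end{cor}

\begin{proof}
The normal form splits $k((\nu^{-1/q}))^{n+1}$ into $z$-stable lines $L_1,\dots,L_{n+1}$.
The term $\nu^\sigma u_a$ is an invariant of $L_a$, and the $u_a$ are distinct.
So the lines are pairwise non-isomorphic, and every $z$-stable subspace is a sum of some of them.

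The automorphism $\nu^{1/q}\mapsto e^{2\pi i/q}\nu^{1/q}$ commutes with $z$.
It therefore permutes the lines, and it multiplies the invariants $u_a$ by a root of unity.
The ratios $u_a/u_b$ are not constant, so it fixes each line.
Thus each $L_a$ is defined over $k((\nu^{-1}))$, and $\sigma$ is an integer.
Multiply $S$ by $\nu^{-\sigma}$, which preserves \eqref{compat}.
Truncating generators of the lines $L_a$ gives the first statement.
The Galois group of $k/K$ also permutes the lines, which gives the second.

Let $M'\subset k(\nu)^{n+1}$ be a $z$-stable subspace.
Its completion is a sum of lines $L_a$, so $M'$ is stable under the connection by Lemma \ref{connection}.
It is defined over $K''(\nu)$ for a finite extension $K''$ of $K$.
If $M'$ is proper and non-zero, then for all but finitely many $\nu$ the representation $\rho_\nu$ is reducible on a fixed subgroup of finite index.
Letting $\nu\to0$ contradicts (R.1).
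\end{proof}

\section{The local system on the sphere}\label{sphere}

In this section we read the operator $z$ as a coordinate on the sphere.

Put $M=K(\nu)^{n+1}$.
The operators $z$ and $\nu$ on $M$ satisfy $z\nu=(\nu+1)z$.
This is the relation between $z$ and $-z\partial_z$.
So setting $\nu=-z\partial_z$ makes $M$ a module over the ring $\mathcal D=K[z^{\pm1}]\langle\partial_z\rangle$.
By \eqref{compat}, the connection $\nabla=d+A$ commutes with both $z$ and $\nu$.

\subsection{A Fuchsian system}

\begin{lemma}\label{simple}
The module $M$ contains a unique simple $\mathcal D$-submodule $N$, and $N$ is stable under $\nabla$.
It is the minimal extension to the multiplicative group of an irreducible connection $V$ over $K(z)$.
The singular points of $V$ are regular and lie among $0,\infty,u_1,\dots,u_{n+1}$.
Moreover, $V$ is contained in a connection which has at each $u_a$ at most a simple pole, with residue of rank at most one.
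\end{lemma}

\begin{proof}
We first work over $k$, with the basis $e_1,\dots,e_{n+1}$ from Corollary \ref{shape}.
Let $\Lambda=k[\nu]^{n+1}$, and let $M_-$ be the space of vectors that vanish at $\nu=\infty$.
Then $k(\nu)^{n+1}=\Lambda\oplus M_-$, and $z$ preserves $M_-$.
For $j\geq1$ put
\[
\Lambda_j=\Lambda+z\Lambda+\dots+z^j\Lambda,\qquad F_j=\Lambda_j\cap M_-.
\]
Each $\Lambda_j$ is a finitely generated $k[\nu]$-module.
So $\Lambda_j=\Lambda\oplus F_j$, with $F_j$ of finite dimension over $k$.
From $\Lambda_{j+1}=\Lambda_1+zF_j$ we get $F_{j+1}=F_1+zF_j$.
Hence $F=\bigcup F_j$ is a finitely generated $k[z]$-module.

Since $S=\diag(u_a)+O(\nu^{-1})$, the vector $f_a=(z-u_a)e_a$ lies in $F_1$.
If $f\in F_j$, then $\nu f$ lies in $\Lambda_j$ and is bounded at infinity.
So there are $c_a\in k$ and $f'\in F_j$ with $\nu f=f'+\sum c_ae_a$.
After inverting $p(z)$ this reads
\begin{equation}\label{fuchs}
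-z\partial_z f=f'+\sum_{a=1}^{n+1}\frac{c_a}{z-u_a}\,f_a.
\end{equation}

Let $N_0=\sum_{j\in\Z}z^j\Lambda$ be the submodule generated by the $e_a$.
By \eqref{fuchs}, the module $N_0[1/p]$ is generated by $F$ over $k[z^{\pm1},1/p]$.
So $N_0$ is holonomic, and the image of $F$ is a lattice in the connection $k(z)\otimes N_0$.
Equation \eqref{fuchs} shows that this connection has a regular singularity at $0$.
It also shows that the only other poles in the affine line are at the $u_a$, that they are simple, and that their residues have rank at most one.
The same argument with $z^{-1}$ in place of $z$ shows that $\infty$ is a regular singularity.

Being holonomic, $N_0$ has a simple submodule.
By Corollary \ref{shape}, every non-zero submodule of $k(\nu)^{n+1}$ spans it over $k(\nu)$, so any two non-zero submodules meet.
The simple submodule is therefore unique.
It is thus Galois invariant, and it descends to a submodule $N\subset M$ with the same property.

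If the simple submodule had $k[z]$-torsion, it would contain an eigenvector of $z$.
This vector would span a $z$-stable line, which Corollary \ref{shape} excludes.
So $N$ is the minimal extension of the irreducible connection $V=K(z)\otimes N$.
Over $k$, this connection is contained in $k(z)\otimes N_0$.

Finally, let $\partial$ be a derivation of $K$ over $\C$.
The map $N\to M/N$ induced by $\nabla_\partial$ is $\mathcal D$-linear.
It is not injective, because $M/N$ is a torsion module over $K[\nu]$ and $N$ is not.
Since $N$ is simple, the map is zero.
\end{proof}

The module $N[1/p]$ is finitely generated over $K[z^{\pm1},1/p]$, and it carries an integrable connection in the variables of $U$ as well as in $z$.
So there is a non-empty Zariski open set $U_0\subset U$ over which it spreads out to a flat vector bundle on
\[
\{(x,z)\in U_0\times\C^*\colon z\notin u(x)\},\qquad u(x)=\{u_1(x),\dots,u_{n+1}(x)\}.
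\]
We shrink $U_0$ so that the $u_a(x)$ are distinct and non-zero.
Let $\V$ be the local system of horizontal sections, and let $\V_x$ be its restriction to $\C^*\setminus u(x)$.
For very general $x$, the specialisation of $N$ at $x$ has the properties listed in Lemma \ref{simple}.
In particular $\V_x$ is irreducible.

Let $\g=(g_0,s_1,\dots,s_{n+1})$ be the monodromy of $\V_x$.
Then $\rank(s_a-I)\leq1$.
Indeed, a system of rank $r'$ with a simple pole whose residue has rank at most one has at least $r'-1$ independent holomorphic solutions near the pole.
To see this, take a local coordinate $\zeta$ and write the system as $\zeta y'-R(\zeta)y=0$.
This operator has index zero on holomorphic germs, and the constant terms of its values lie in $\im R(0)$.

\subsection{Recovering the family}

\begin{prop}\label{recover}
The collection $\g$ is a tuple.
For $\nu$ near $0$ and $t=e^{-2\pi i\nu}$, the local system on $U_0$ with fibres $H^1(\C^*,j_*(\V_x\otimes z^{-\nu}))\cong W(\g_t)$ has monodromy $\rho_\nu$.
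\end{prop}

\begin{proof}
Over $k$, the module $N$ lies in $\sum_jz^j\Lambda$ and contains a non-zero polynomial multiple of $\Lambda$.
The poles of the elements of $\sum_j z^j\Lambda$ lie in finitely many orbits of $\Z$.
So for $c\in\C$ outside a countable set, $N$ and $\Lambda$ have the same localisation at $\nu=c$.
Therefore
\[
N/(\nu-c)N=N/(z\partial_z+c)N,
\]
with the connection induced by $\nabla$, is the generic fibre of $(E_c,\nabla_c)$.

The right hand side is the first relative de Rham cohomology of $N\otimes z^c$, and the induced connection is its Gauss--Manin connection.
The module $N$ is regular and is the minimal extension of $V$.
By the Riemann--Hilbert correspondence, this cohomology specialises at a very general $x$ to
\[
H^1(\C^*,j_*(\V_x\otimes z^{-c}))\subset H^1(\C^*\setminus u(x),\V_x\otimes z^{-c}).
\]
This identification is compatible with the Gauss--Manin connections.
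For general $c$ the first space has dimension $\sum\rank(s_a-I)$.
This must equal $n+1$, so every $s_a-I$ has rank one and $\g$ is a tuple.

We now have two holomorphic families of representations of $\pi_1(U_0)$ of rank $n+1$, which agree outside a countable set of parameters.
Their characters therefore agree for all $\nu$ near $0$.
For these values $\rho_\nu$ is irreducible, so the representations are isomorphic.
\end{proof}

\section{Main theorem}\label{mainthm}

We first state what has been proved for an arbitrary admissible representation.

\begin{theo}\label{local}
Let $U$ be a smooth connected quasi-projective variety of dimension $n\geq 2$, and let $\rho_0\colon\pi_1(U)\to SL_{n+1}(\C)$ be admissible.
Then there are a tuple $\g$ with finite orbit, a non-empty Zariski open set $U_0\subset U$ and a dominant morphism $U_0\to H(\g)$ under which $\rho_\g$ pulls back to the projectivisation of $\rho_0$.
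The twists $\rho_{\g_t}$ pull back to a non-trivial deformation of it.
\end{theo}

\begin{proof}
Take $U_0$ and $\g$ from Section \ref{sphere}.
By Proposition \ref{points}, the morphism $U_0\to\mathcal Q$ given by $x\mapsto u(x)$ is dominant.
So the image of $\pi_1(U_0)$ has finite index in the orbifold fundamental group of $\mathcal Q$.
The local systems $\V_x$ are restrictions of a single local system $\V$, so this image fixes the class of $\g$.
Hence the orbit of $\g$ is finite and the morphism lifts to $H(\g)$.
Proposition \ref{recover} identifies the pull-backs, and the deformation is non-trivial because $\delta\neq0$.
\end{proof}

For lattices this becomes an equivalence.

\begin{theo}\label{main}
Let $\Gamma_0$ be a lattice in $PU(n,1)$, $n\geq2$, cocompact or not, arithmetic or not.
The following are equivalent.
\begin{enumerate}
\item Some lattice commensurable with $\Gamma_0$ has variable cone angles.
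\item Up to conjugation, $\Gamma_0$ is commensurable with $\Gamma(\g)$ for a tuple $\g=(g_0,s_1,\dots,s_{n+1})$ which has finite orbit and uniformises.
\end{enumerate}
In particular, under the first condition a ball quotient commensurable with $\Gamma_0\backslash\hn$ is birational to the finite cover $H(\g)$ of $M_{0,n+3}/S_{n+1}$.
\end{theo}

\begin{proof}
Suppose that $\g$ uniformises.
The fundamental group of a non-empty Zariski open subset of $H(\g)$ surjects onto that of $H(\g)$.
So by Lemma \ref{twist} the lattice $\Gamma(\g)$ has variable cone angles.

Conversely, assume the first condition.
Take $\Gamma$, $U$ and $\rho_0$ from Proposition \ref{reduction}, and identify $\Gamma$ with its image in $PU(n,1)$.
Theorem \ref{local} gives a tuple $\g$ and a dominant morphism $U_0\to H(\g)$.
After shrinking, this is a finite \'etale cover $U_0\to H_0$ of some degree $e$, where $H_0\subset H(\g)$ is a Zariski open set with no orbifold points.
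Thus $\Gamma(\g)$ contains $\Gamma$, and
\begin{equation}\label{index}
[\Gamma(\g):\Gamma]\leq e.
\end{equation}

Let $\Pi$ be a normal subgroup of finite index in $\pi_1(H_0)$ contained in $\pi_1(U_0)$.
The group $\Gamma(\g)$ normalises the lattice $\rho_0(\Pi)$, so it preserves the Hermitian form up to real multiples.
The multiples are positive because $n\geq2$.
Hence $\Gamma(\g)$ lies in $PU(n,1)$, and by \eqref{index} it is a lattice.

The varieties $U_0$ and $H_0$ have the same universal cover.
Let $f$ be the map from this cover to $\hn$ which lifts the inclusion $U_0\subset\Gamma\backslash\hn$.
For $h\in\pi_1(H_0)$, the map $\rho_\g(h)^{-1}\circ f\circ h$ is holomorphic and $\Pi$-equivariant, as is $f$.
The two maps define variations of Hodge structure on the same irreducible local system, over the cover of $H_0$ with group $\Pi$.
By Theorem \ref{hodge} they are equal.

So $f$ is equivariant under all of $\pi_1(H_0)$ and induces a map
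\[
\varphi\colon H_0\to\Gamma(\g)\backslash\hn.
\]
Its composition with $U_0\to H_0$ is the restriction of the natural map $\Gamma\backslash\hn\to\Gamma(\g)\backslash\hn$.
This shows that $\varphi$ is algebraic and that $e\cdot\deg\varphi=[\Gamma(\g):\Gamma]$.
By \eqref{index}, $\varphi$ has degree one.
It identifies $\rho_\g$ with the holonomy by construction, so $\g$ uniformises.
\end{proof}

\begin{cor}
If a lattice in $PU(n,1)$, $n\geq 2$, has variable cone angles, then one of its subgroups of finite index is a quotient of a subgroup of finite index in the mapping class group of the sphere with $n+3$ punctures.
\end{cor}

\begin{proof}
The group $\Gamma(\g)$ is a quotient of the orbifold fundamental group of $H(\g)$, which has finite index in that mapping class group.
\end{proof}

\begin{rk}
The tuple is not unique.
When the angles can move in several directions, each rational direction $\delta$ gives a tuple.
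One may also multiply $S(\nu)$ by a rational function of $\nu$ equal to $1$ at infinity.
This can change the rank of $\g$, but it does not change the family $\rho_\nu$.
\end{rk}

\section{Previously known cases}\label{known}

In this section we locate the classical constructions inside Theorem \ref{main}.
Nothing here is used in the proofs.

\subsection{Deligne--Mostow lattices}

A tuple of rank one is a collection of numbers $e^{2\pi i\mu_a}$, and its orbit is always finite.
The Hurwitz space is the quotient of $M_{0,n+3}$ by the permutations of the points $u_a$ that preserve the weights.
When the monodromy at $0$ and $\infty$ is non-trivial, $W(\g)$ is the cohomology group studied in \cite{DM}.
For weights in $(0,1)$ with sum $2$, Mostow's condition $\Sigma$INT \cite{mostow}, taken with respect to these permutations, implies that $\g$ uniformises.

For the lattices with three fold symmetry in \cite{pasquinelli}, the points $u_1,u_2,u_3$ are the three cone points of weight $\frac12-\frac1p$.
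The other two are placed at $0$ and $\infty$, with weights $\frac12+\frac1p-\frac1k$ and $\frac2p+\frac1k$.
Twisting changes $k$ and leaves $p$ fixed.
The Dehn twist in Lemma \ref{twist} is the butterfly move, whose eigenvalue $e^{2\pi i/k}$ moves with the twist.

\subsection{Reflection arrangements}

The lattices of \cite{CHL} have variable cone angles by construction, since the weights of a Dunkl connection can be scaled.
For a finite group generated by $n+1$ reflections of order two in $\C^{n+1}$, with all weights equal, the conclusion of Theorem \ref{main} is visible in the literature.
One takes $g_0=I$, and for the $s_a$ one takes reflections whose product is a Coxeter element.
The relevant cover of the configuration space is the Lyashko--Looijenga covering \cite{bessis}, and the isomonodromic interpretation is developed in \cite{boalch, KMS, AL}.
This includes the group $G_{29}$, which gives Deraux's non-arithmetic lattice in $PU(3,1)$.

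Theorem \ref{main} gives such a description without any reflection group being assumed.
It applies to all the lattices of \cite{CHL}, to the restriction to a mirror used in \cite{yu}, and to any family on any other variety that may be found.

The search for further lattices with variable angles is thus a question about tuples: which ones have finite orbit, and which of those uniformise.
Finite orbits in rank two are studied in \cite{LT} and \cite{LLL}.
We do not know whether a tuple with $n\geq4$ can uniformise a non-arithmetic lattice.

\end{document}
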